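\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}
\newcommand{\Og}{\mathcal{O}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wild}{\mathrm{wild}}
\newcommand{\tame}{\mathrm{tame}}

\title{Ogg's inequality for base change conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

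\begin{document}
\maketitle

\begin{abstract}
We bound Chai's base change conductor $c(A)$ of an arbitrary semiabelian variety from below in terms of ramification: if the action of inertia on the Tate module has a slope $u$ of multiplicity $m$, then $(u+1)m\le 12\,c(A)$. The constant is optimal, and for elliptic curves this is Ogg's inequality between conductor and discriminant. We deduce that the wild part of the base change conductor vanishes only in the tamely ramified case, which answers a question of Eriksson, Halle, and Nicaise that was open even for Jacobians. We also show that, in every characteristic, the base change conductor and the Artin conductor of an Abelian variety bound each other up to factors linear in the dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field whose residue field $k$ is perfect of characteristic $p\ge 0$, and let $A$ be a semiabelian variety over $K$. For a finite separable extension $K'/K$, write $\mathscr{A}$ and $\mathscr{A}_{K'}$ for the Néron lft-models of $A$ and $A_{K'}$, and put
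$$c(A,K'/K):=\frac{1}{e_{K'/K}}\length_{\Og_{K'}}\coker\bigl(\Lie\mathscr{A}\otimes_{\Og_K}\Og_{K'}\to\Lie\mathscr{A}_{K'}\bigr).$$
Once $A_{K'}$ has semiabelian reduction, this number no longer depends on $K'$. It is then Chai's \emph{base change conductor} $c(A)$ \cite{Chai}. Halle and Nicaise \cite{HN} split it as $c_{\tame}(A)+c_{\wild}(A)$. The first summand is the supremum of $c(A,K'/K)$ over all tame extensions, or equivalently the sum of Edixhoven's jumps \cite{Ed}.

The classical measure of bad reduction is of a different nature. Fix a prime $\ell\ne p$, and let $V(A)$ be the semisimplification of the rational $\ell$-adic Tate module as a representation of the inertia group $I$. Using the upper numbering, we put
$$m_u(A):=\dim V(A)^{I^{u+}}-\dim V(A)^{I^{u}}\qquad(u\ge0),$$
and we call $u$ a \emph{slope} of $A$ if $m_u(A)>0$. Thus $A$ is tamely ramified if and only if it has no positive slope. The Artin conductor of $V(A)$ is
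$$a(A)=\sum_u\,(u+1)\,m_u(A).$$
For an Abelian variety, the usual conductor exponent is the sum of $a(A)$ and the toric rank of the reduction.

For a torus, $c(A)=a(A)/2$ by the theorem of Chai, Yu, and de Shalit \cite{CY}. Overkamp and Suzuki \cite{OS} proved Chai's additivity conjecture, and so reduced the study of $c(-)$ to tori and Abelian varieties with potentially good reduction. For the latter, $c(A)$ is not a function of $V(A)$, and it is not even invariant under isogeny \cite[6.10]{Chai}. This leaves two basic questions:
\begin{itemize}
\item[(i)] To what extent does $c(A)$ control the ramification of $V(A)$?
\item[(ii)] Does $c_{\wild}(A)=0$ force $A$ to be tamely ramified?
\end{itemize}
Question (ii) is raised by Eriksson, Halle, and Nicaise \cite[Section 3.2]{EHN}, who point out that it is open even for Jacobians. Beyond tori, answers were available in the following cases:
\begin{itemize}
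\item For an elliptic curve with potentially good reduction, $12\,c(A)$ is the valuation of the minimal discriminant. The formula of Ogg and Saito \cite{Ogg,Saito} therefore gives $a(A)\le12\,c(A)$.
\item If $A$ has potentially ordinary reduction, then $a(A)/4\le c(A)\le a(A)/2$ by Chai \cite{Chai}, and Chai and Kappen \cite{CK} give an exact formula.
\item For the Jacobian of a curve with potentially good reduction, $c_{\wild}$ is computed in \cite{EHN} when the Galois quotient of the smooth model has only weak wild quotient singularities.
\end{itemize}
We shall show that Ogg's inequality holds slope by slope, with the same constant, in every dimension and characteristic and with no assumption on the reduction.

\begin{theorem}\label{main}
Let $A$ be a semiabelian variety over $K$. Then
$$(u+1)\,m_u(A)\le12\,c(A)$$
for all $u\ge0$. More generally, if $0\le u_1<\dots<u_n$ and $u_0:=-1$, then
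$$\sum_{j=1}^n(u_j-u_{j-1})\,m_{u_j}(A)\le12\,c(A).$$
\end{theorem}

This gives an affirmative answer to question (ii), in a quantitative form.

\begin{theorem}\label{wildthm}
For every semiabelian variety $A$ over $K$ and all $u>0$, we have
$$u\,m_u(A)\le12\,c_{\wild}(A).$$
In particular, $c(A)=c_{\tame}(A)$ if and only if $A$ is tamely ramified.
\end{theorem}

Both bounds are attained in every dimension and for arbitrarily large slopes; see Subsection \ref{sharp}. Our answer to question (i) is the following.

\begin{theorem}\label{compthm}
Let $A$ be an Abelian variety of dimension $g$ over $K$ which does not have semiabelian reduction, and let $r$ be the number of its slopes. Let $d(A)$ be the valuation of the different of the minimal extension of $\widehat{K^{\mathrm{sh}}}$ over which $A$ has semiabelian reduction, normalised so that a uniformiser of $K$ has valuation $1$.
\begin{itemize}
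\item[(i)] We have $a(A)\le12\,r\,c(A)\le 12\,g\,c(A)$.
\item[(ii)] We have $a(A)\le12\,c(A)$ if $r=1$, and also if $K$ has characteristic $p>0$ and $A$ becomes constant over a finite separable extension.
\item[(iii)] We have $d(A)/6<c(A)\le g\,d(A)<g\,a(A)/2$.
\end{itemize}
\end{theorem}

The upper bounds in (iii) are elementary, and estimates in that direction can be found in \cite{Lu}. The lower bounds are the new content. They have several consequences:
\begin{itemize}
\item Since $d(A)$ is an isogeny invariant, the base change conductor varies by a factor less than $6g$ in an isogeny class. The factor is less than $6$ if there is only one slope and $V(A)^I=0$.
\item Over any global field, the gap between the Faltings height and the stable Faltings height controls the additive and wild part of the conductor, also when $p$ is small compared with $g$. It controls the ramification needed for semiabelian reduction with a constant that is independent of $g$ (Corollary \ref{heights}).
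\item For an Abelian variety of dimension $g$ attached to a newform on $\Gamma_0(N)$, this gap is at least $\frac{g}{12}\sum_{p^2\mid N}v_p(N)\log p$ (Corollary \ref{newforms}).
\end{itemize}
We expect that $a(A)\le12\,c(A)$ holds for all $A$, but we have not been able to remove the factor $r$ from Theorem \ref{compthm}(i) in general. Our method treats the slopes one at a time, and the failure of additivity found in \cite{OS} prevents us from simply adding up their contributions.

The proof takes place on the special fibre of $\mathscr{A}_{K'}$, whose functions we filter by the order to which they vanish on $\mathscr{A}\times_{\Og_K}\Og_{K'}$. We show that $c(A,K'/K)$ can be read off exactly from this filtration (Proposition \ref{formula}), building on the study of dilatations by Liu, Lorenzini, and Raynaud \cite{LLR}. Next we construct an element of the group algebra of the last ramification group which raises the filtration by a large amount (Lemma \ref{divided}). It is a divided difference, and it plays a role similar to that of the top operator of a Galois scaffold \cite{BCE}. Finally, we compare this shift with the degree of the isogeny $\sigma-1$, where $\sigma$ is an automorphism of order $p$ of an Abelian variety over $k$ (Proposition \ref{key}). This last step is in the spirit of the inequality of de Fernex, Ein, and Mustață between multiplicities and log canonical thresholds \cite{dFEM}.

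All local invariants above are unchanged on passing to $\widehat{K^{\mathrm{sh}}}$. We therefore take $k$ to be algebraically closed from now on, so that $I$ is the absolute Galois group of $K$. All group schemes are commutative.

\section{Filtered formal groups}

In this section we assume that $p>0$.

\subsection{Two invariants of a filtration}

Let $R$ be a Noetherian local $k$-algebra with maximal ideal $\m$ and residue field $k$. By a \emph{filtration} on $R$ we mean a chain of ideals $R=F^0\supseteq F^1\supseteq\cdots$ with $F^1\subseteq\m$ and $F^aF^b\subseteq F^{a+b}$. Put $F^0_+:=\m$ and $F^w_+:=F^w$ for $w\ge1$, and define
$$\delta(R):=\sum_{w\ge1}\dim_k\Bigl(F^w\Big/\sum_{a+b=w,\ a,b\ge0}F^a_+F^b_+\Bigr).$$
This invariant, which may be infinite, is unchanged by completion. It cannot increase when $R$ is replaced by a quotient with the image filtration.

Now let $\Gamma$ be a smooth formal group of dimension $h$ over $k$, with coordinate ring $R$.

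\begin{definition}
A filtration on $R$ is a \emph{weight filtration} on $\Gamma$ if
\begin{itemize}
\item[(a)] the comultiplication sends $F^w$ into $\sum_{a+b=w}F^a\widehat\otimes F^b$, and the inversion preserves $F^w$,
\item[(b)] the $F^w$ define the $\m$-adic topology, and
\item[(c)] the $k$-algebra $\gr R=\bigoplus_w F^w/F^{w+1}$ is finitely generated.
\end{itemize}
In this case $P_\Gamma(X):=\sum_w\dim_k(F^w/F^{w+1})X^w$ is a rational function, and we put
$$\nu(\Gamma):=-\deg P_\Gamma.$$
\end{definition}

For a weight filtration, $\gr R$ is a graded Hopf algebra whose part of degree zero is local and Artinian.

\begin{lemma}\label{criterion}
A filtration satisfying (a) is a weight filtration as soon as $R/F^1$ has finite length and $\delta(R)<\infty$.
\end{lemma}

\begin{proof}
The ideals $F^w\supseteq(F^1)^w$ are open. Since $\delta(R)$ is finite, Nakayama's lemma provides some $w_0\ge 1$ such that $F^w=\sum_{0<a<w}F^aF^{w-a}$ for all $w>w_0$. Hence $\gr R$ is generated in degrees at most $w_0$, and $F^w\subseteq\m^{\lceil w/w_0\rceil}$.
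\end{proof}

\begin{lemma}\label{additive}
Let $0\to\Gamma'\to\Gamma\to\Gamma''\to0$ be an exact sequence of smooth formal groups. A weight filtration on $\Gamma$ induces weight filtrations on $\Gamma'$ and $\Gamma''$, and $\nu(\Gamma)=\nu(\Gamma')+\nu(\Gamma'')$.
\end{lemma}

\begin{proof}
Let $R''\subseteq R$ and $R'=R/\m_{R''}R$ be the coordinate rings, filtered by intersection and by image, respectively. The assertion about $R'$ is clear. For $R''$, condition (a) follows by linear algebra and (b) from Chevalley's lemma. Moreover, $\gr R''$ is a Hopf subalgebra of $\gr R$. It is therefore finitely generated, and $\gr R$ is faithfully flat over it \cite[Chapter 14]{Wat}.

Both rings are graded with local Artinian part of degree zero, so $\gr R$ is free over $\gr R''$ on homogeneous elements $\bar b_i$, say of degrees $n_i$. Choose lifts $b_i\in F^{n_i}$. By completeness,
$$F^wR=\prod_i\,(F^{w-n_i}R'')\,b_i$$
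for all $w$, where $F^n=F^0$ for $n<0$. It follows that the $b_i$ with $n_i\ge w$ form a topological basis of $F^wR'$. Thus $P_{\Gamma'}=\sum_iX^{n_i}$ and $P_\Gamma=P_{\Gamma'}P_{\Gamma''}$.
\end{proof}

\subsection{The structure of a weight filtration}

\begin{proposition}\label{structure}
Given a weight filtration on $\Gamma$, there exist a regular system of parameters $\xi_1,\dots,\xi_h$ of $R$, integers $0\le x_i\le t_i$, and rational numbers $z_i>0$ with the following properties:
\begin{itemize}
\item[(i)] $\xi_i\in F^{x_i}$, and the image of $F^w_+$ in $\m/\m^2$ is spanned by the $\xi_i$ with $x_i\ge w$;
\item[(ii)] $\dim_kR/F^w\sim w^h/(h!\,z_1\cdots z_h)$ as $w\to\infty$;
\item[(iii)] $z_i\le x_i+(t_i-x_i)/p$ for all $i$;
\item[(iv)] $t_1+\dots+t_h=\nu(\Gamma)\le\delta(R)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a presentation of $\gr R$.} The completed local ring of an algebraic group over $k$ at the origin has the form $k[\![Y_1,\dots,Y_n]\!]/(Y_j^{q_j}:j\in J)$, where $J\subseteq\{1,\dots,n\}$ and the $q_j>1$ are powers of $p$ \cite[III, \S3, 6.1]{DG}. We apply this to $\Spec\gr R$.

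The generators may be taken homogeneous. Indeed, the ideals $\{y:y^{p^i}=0\}$ are homogeneous, so their images form a flag of graded subspaces of the cotangent space. Choose a homogeneous basis adapted to this flag, and lift it to homogeneous elements of the corresponding ideals. This defines a surjection from a ring of the same shape, and a surjective endomorphism of a Noetherian ring is bijective. Consequently
$$\gr R=k[Y_1,\dots,Y_n]/(Y_j^{q_j}:j\in J),$$
where $Y_j$ has degree $w_j\ge0$, and $w_j>0$ for $j\notin J$. Computing the Hilbert series gives
\begin{equation}\label{nu}
\nu(\Gamma)=\sum_{j=1}^nw_j-\sum_{j\in J}q_jw_j.
\end{equation}

\emph{Step 2: a presentation of $R$.} Lift $Y_j$ to $y_j\in F_+^{w_j}$. Give a monomial $Y^\alpha$ the weight $\sum\alpha_jw_j$, and call it \emph{reduced} if $\alpha_j<q_j$ for all $j\in J$. The reduced monomials in the $y_j$ of weight at least $w$ form a topological basis of $F^w$. In particular, $R$ is finite and free over $k[\![y_j:j\notin J]\!]$, so that $n-|J|=h$.

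For $j\in J$ we can write $y_j^{q_j}=g_j(y)$, where $g_j$ involves only monomials of weight greater than $q_jw_j$. Put $r_j:=Y_j^{q_j}-g_j(Y)$. Let $\widetilde F^w\subseteq k[\![Y]\!]$ consist of the series in monomials of weight at least $w$. Replacing $Y_j^{q_j}$ by $g_j$ repeatedly is a convergent process. It shows that each element of $\widetilde F^w$ is congruent to a series in reduced monomials modulo $\sum_j\widetilde F^{w-q_jw_j}r_j$. Hence
\begin{equation}\label{kernel}
\ker(\widetilde F^w\to F^w)=\sum_{j\in J}\widetilde F^{w-q_jw_j}\,r_j .
\end{equation}
In particular $R=k[\![Y]\!]/(r_j:j\in J)$. Since $R$ is regular of dimension $n-|J|$, the linear parts of the $r_j$ are linearly independent. Note that the linear part of $r_j$ involves only variables of weight greater than $q_jw_j$.

\emph{Step 3: the bound by $\delta(R)$.} For $w\ge1$, let $\Lambda_w$ be the space of linear forms in the $Y_j$ with $w_j\ge w$, modulo the linear parts of the $r_j$ with $q_jw_j\ge w$. By \eqref{kernel}, taking linear parts defines a surjection $F^w\to\Lambda_w$, and this map kills $F^a_+F^b_+$ whenever $a+b=w$. By \eqref{nu} we have $\sum_{w\ge1}\dim\Lambda_w=\nu(\Gamma)$. Thus $\nu(\Gamma)\le\delta(R)$.

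\emph{Step 4: chains of generators.} The image of $F^w_+$ in $\m/\m^2$ is spanned by the $y_j$ with $w_j\ge w$. After renumbering, we may therefore assume that $\xi_i:=y_i$ and $x_i:=w_i$, for $1\le i\le h$, satisfy (i). The matrix of the linear parts of the $r_j$ in the remaining variables $Y_{h+1},\dots,Y_n$ is then invertible. A non-zero term of its determinant gives a bijection $\pi\colon J\to\{h+1,\dots,n\}$ with $w_{\pi(j)}>q_jw_j$ for all $j$.

Starting from $i\le h$, apply $\pi$ for as long as it is defined. This produces a chain $i=i_0,i_1,\dots,i_l$ with $i_0,\dots,i_{l-1}\in J$ and $i_l\notin J$. As $\pi$ strictly increases weights, the $h$ chains are finite and partition $\{1,\dots,n\}$. Put $d_a:=w_{i_{a+1}}-q_{i_a}w_{i_a}>0$ and
$$t_i:=x_i+\sum_{a<l}d_a,\qquad z_i:=\frac{w_{i_l}}{q_{i_0}\cdots q_{i_{l-1}}}=x_i+\sum_{a<l}\frac{d_a}{q_{i_0}\cdots q_{i_a}}.$$
Then (iii) is evident, and the equality in (iv) follows from \eqref{nu}. Counting the reduced monomials of weight less than $w$ gives (ii).
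\end{proof}

\subsection{Automorphisms which raise the weight}

The constant $12$ in the wild case comes from the next result.

\begin{proposition}\label{key}
Let $\Gamma$ carry a weight filtration, and assume that $N:=2h/(p-1)$ is an integer. Let $\sigma$ be an automorphism of $\Gamma$ such that $\ker(\sigma-1)$ is finite of order at most $p^N$. Suppose that there is an integer $\gamma>0$ with $(\sigma^*-1)F^w\subseteq F^{w+\gamma}$ for all $w\ge0$. Then
$$\nu(\Gamma)\ge\frac{p\,h\,\gamma}{6}.$$
\end{proposition}

\begin{proof}
We use the notation of Proposition \ref{structure}. The functions $\varphi_i:=\sigma^*\xi_i-\xi_i$ lie in $F^{x_i+\gamma}$ and generate the ideal of $\ker(\sigma-1)$. So $R$ is free of rank at most $p^N$ over $k[\![\varphi_1,\dots,\varphi_h]\!]$, and $F^w$ contains every monomial $\varphi^\alpha$ with $\sum\alpha_i(x_i+\gamma)\ge w$. Comparing colengths as $w\to\infty$ yields
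\begin{equation}\label{product}
\prod_{i=1}^h\frac{x_i+\gamma}{z_i}\le p^N .
\end{equation}

The cokernel of $\sigma^*-1$ on $\m/\m^2$ is the cotangent space of $\ker(\sigma-1)$, so its dimension is at most $N$. The cokernel of $(\sigma^*-1)^j$ thus has dimension at most $jN$. As the image of this operator lies in the image of $F^{j\gamma}$, we obtain
\begin{equation}\label{blocks}
\#\{i:x_i<j\gamma\}\le jN\qquad(j\ge1).
\end{equation}

The remainder of the argument is numerical. Dividing all $x_i,t_i,z_i$ by $\gamma$, we may assume that $\gamma=1$. For fixed $t>0$, the function $x\mapsto(x+1)/(x+(t-x)/p)$ is monotonic on $[0,t]$, so it is bounded below there by
$$\rho(t):=\min\{1+1/t,\ p/t\}.$$
Hence \eqref{product} and Proposition \ref{structure}(iii) give $\sum_i\log\rho(t_i)\le N\log p$.

If $p=2$, put $t_*:=1/3$. If $p$ is odd, write $p=2n+1$ and put $t_*:=n/(n+1)$. Let
$$\mu:=t_*(1+t_*),\qquad f(t):=t+\mu\log\rho(t).$$
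The derivative of $f$ is $1-\mu/(t(1+t))$ for $t<p-1$, and $1-\mu/t$ for $t>p-1$. Since $\mu<p-1$, the function $f$ decreases on $(0,t_*]$ and increases on $[t_*,\infty)$. Moreover,
$$\nu(\Gamma)=\sum_it_i\ge\sum_if(t_i)-\mu N\log p.$$

For $p=2$ we have $N=2h$ and $\rho(t_*)=4$. The right hand side is therefore at least $h/3=ph/6$.

For odd $p$ we have $h=nN$. By \eqref{blocks}, the indices can be divided into $n$ blocks of size $N$, numbered $j=0,\dots,n-1$, such that $t_i\ge x_i\ge j$ in block $j$. Since $t_*<1$, it follows that
$$\sum_if(t_i)\ge N\bigl(f(t_*)+f(1)+\dots+f(n-1)\bigr).$$
Now $\rho(t_*)\rho(1)\cdots\rho(n-1)=\frac{2n+1}{n}\cdot n=p$, so the logarithms cancel and
$$\frac{\nu(\Gamma)}{h}\ge\frac1{n+1}+\frac{n-1}2=\frac p6+\frac{(n-1)(n-2)}{6(n+1)}\ge\frac p6.\qedhere$$
\end{proof}

\section{Base change conductors from filtrations}

Let $\Og$ be a complete discrete valuation ring with uniformiser $s$ and residue field $k$. Let $f\colon\mathscr{G}\to\mathscr{H}$ be a homomorphism of smooth separated $\Og$-group schemes of finite type with connected fibres, and assume that $f$ is an isomorphism on generic fibres. Such a map is a composition of dilatations \cite[Corollary 2.3]{LLR}, and hence affine.

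For $w\ge0$, let $\mathscr{I}_w\subseteq\Og_{\mathscr{H}}$ be the ideal of functions whose pullback to $\mathscr{G}$ is divisible by $s^w$. Let $F^w\subseteq\Og_{\mathscr{H}_k}$ be the image of $\mathscr{I}_w$. Then $F^aF^b\subseteq F^{a+b}$, and $F^1$ is the ideal of the image of $\mathscr{G}_k$.

\begin{lemma}\label{hopf}
The inversion of $\mathscr{H}_k$ preserves $F^w$, and the pullback of $F^w$ along the group law is contained in $\sum_{a+b=w}F^a\boxtimes F^b$.
\end{lemma}

\begin{proof}
Since $f$ is a homomorphism, the first claim is clear. For the second it suffices to show that the ideals attached to $f\times f$ are the $\sum_{a+b=w}\mathscr{I}_a\boxtimes\mathscr{I}_b$.

Locally on the two factors, $f$ is given by inclusions $C\subseteq D$ and $C'\subseteq D'$ of flat $\Og$-algebras which become equalities after inverting $s$. Let $\phi\in(C\otimes C')\cap s^w(D\otimes D')$. Choose finitely generated submodules $M\subseteq C$ and $M\subseteq N\subseteq D$ of the same rank, and similarly $M'\subseteq N'$, such that $\phi$ lies in both $M\otimes M'$ and $s^w(N\otimes N')$. There are bases $(e_i)$ of $N$ and $(e'_j)$ of $N'$ for which $(s^{a_i}e_i)$ and $(s^{b_j}e'_j)$ are bases of $M$ and $M'$. Then
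$$\phi=\sum_{i,j} c_{ij}\,s^{a_i}e_i\otimes s^{b_j}e'_j,$$
with $c_{ij}\in\Og$ of valuation at least $w-a_i-b_j$. As $s^{a_i}e_i\in\mathscr{I}_{a_i}$ and $s^{b_j}e'_j\in\mathscr{I}_{b_j}$, the claim follows.
\end{proof}

Although the filtration $F$ lives on the special fibre of $\mathscr{H}$, it determines the index of $\Lie\mathscr{G}$ in $\Lie\mathscr{H}$:

\begin{proposition}\label{formula}
We have $\length_{\Og}\coker(\Lie\mathscr{G}\to\Lie\mathscr{H})=\delta(\Og_{\mathscr{H}_k,0})$.
\end{proposition}

\begin{proof}
Let $U=\Spec C$ be an affine open neighbourhood of the unit section of $\mathscr{H}$, and write $f^{-1}U=\Spec D$. For $w\in\Z$ put $C_w:=C\cap s^wD$, and consider the graded rings
$$\mathcal{R}:=\bigoplus_{w\in\Z}C_w,\qquad S:=\bigoplus_{w\in\Z}(\Og\cap s^w\Og)=\Og[\alpha,\beta]/(\alpha\beta-s).$$
Here $\alpha$ is the element $1$ in degree $-1$, and $\beta$ is the element $s$ in degree $1$. The ring $\mathcal{R}$ is an algebra over $C\otimes_{\Og}S$, and the unit section gives an augmentation $\mathcal{R}\to S$. We denote its kernel by $\bigoplus_w I_w$.

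The sequence $\beta,\alpha$ is regular on $S$ and on $\mathcal{R}$, with quotients $k$ and
$$\overline{\mathcal{R}}=\bigoplus_{w\ge0}F^w(U_k)/F^{w+1}(U_k).$$
By Lemma \ref{hopf}, $\Spec\overline{\mathcal{R}}$ is a neighbourhood of the origin in a quasi-compact group scheme over $k$, namely the relative spectrum of $\bigoplus F^w/F^{w+1}$ over $\mathscr{H}_k$. Such a group scheme is a filtered limit of algebraic groups with affine transition maps \cite{Per}. Algebraic groups are local complete intersections, and the cotangent complex commutes with filtered colimits of rings \cite{Ill}. Therefore
\begin{equation}\label{lci}
H^{-2}\bigl(L_{\overline{\mathcal{R}}/k}\otimes^L_{\overline{\mathcal{R}}}k\bigr)=0.
\end{equation}

Now put
$$P:=L_{\mathcal{R}/C\otimes S}\otimes^L_{\mathcal{R}}S,\qquad M:=H^0(P).$$
We claim that $\beta$ is injective on $M$. The $S$-algebras $\mathcal{R}$ and $k$ are Tor-independent, and $C\otimes S$ is smooth over $S$. So \eqref{lci} and the transitivity triangle show that $H^{-2}(P\otimes^L_Sk)=0$. This implies that $\alpha$ is injective on $H^{-1}(P\otimes_S^LS/\beta)$. On the other hand $P[1/\alpha]=0$, because $\mathcal{R}[1/\alpha]=(C\otimes S)[1/\alpha]$. Hence $H^{-1}(P\otimes^L_SS/\beta)=0$, which proves the claim.

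Explicitly, $M_w=0$ for $w\le0$, and
$$M_w=I_w\Big/\Bigl(s^wI_0+\sum_{a+b=w}I_aI_b\Bigr)\qquad(w\ge1).$$
The union of the $s^{-w}I_w$ is the augmentation ideal $I_D$ of $D$. The colimit of the $M_w$ along $\beta$ is thus $I_D/(I_0+I_D^2)$. This is the cokernel of the dual of $\Lie f$, which has the same length as $\coker\Lie f$. Because $\beta$ is injective, this length equals $\sum_{w\ge1}\dim_kM_w/\beta M_{w-1}$. Finally, $I_w/sI_{w-1}=F^w(U_k)$ for $w\ge1$, so that
$$M_w/\beta M_{w-1}=F^w\Big/\sum_{a+b=w,\ a,b\ge0}F^a_+F^b_+ .$$
This module is supported at the origin, and the proposition follows.
\end{proof}

\section{The contribution of one slope}

\subsection{Divided differences}

Let $K'/K$ be a Galois extension of degree $e$ with group $G$, and let $s$ be a uniformiser of $K'$. Assume that the largest break $u$ of $G$ in the upper numbering is positive, and put $E:=G^u$. This is an elementary Abelian $p$-group, say of order $q$.

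\begin{lemma}\label{divided}
The number $\gamma:=e(u+1)/p$ is an integer, and there exists $\bar\lambda\in k[E]$ with the following properties:
\begin{itemize}
\item[(i)] For each $w\ge0$ there is an operator $\lambda_w=\sum_{\sigma\in G}a_{\sigma,w}\,\sigma$ with $a_{\sigma,w}\in\Og_{K'}$, which reduces to $\bar\lambda$ modulo $s$ and maps $s^w\Og_{K'}$ into $s^{w+\gamma}\Og_{K'}$.
\item[(ii)] For each surjection $\chi\colon E\to\Z/p\Z$, the image of $\bar\lambda$ in $k[\Z/p\Z]$ generates the augmentation ideal.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be the normalised valuation of $K'$, and put $i(\sigma):=v(\sigma s-s)$. Let $b\ge1$ be the lower break corresponding to $u$. Then $i(\sigma)=b+1$ for $1\ne\sigma\in E$. Outside $E$, the function $i$ is at most $b$ and is constant on cosets of $E$. The map $\theta(\sigma):=(\sigma s-s)/s^{b+1}\bmod s$ embeds $E$ into the additive group of $k$.

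Choose a subset $\Sigma\subseteq G$ which contains $q/p+1$ elements of $E$ and $q/p$ elements of every other coset of $E$. For $\sigma\in\Sigma$ put
$$\Pi_\sigma:=\prod_{\tau\in\Sigma,\ \tau\ne\sigma}(\sigma s-\tau s).$$
If $\sigma\in\Sigma\cap E$, then
$$v(\Pi_\sigma)=\frac qp(b+1)+\frac1p\sum_{\tau\notin E}i(\tau)=\frac1p\sum_{\tau\in G}\min\{i(\tau),b+1\}=\gamma,$$
by \cite[IV, \S3, Lemma 3]{Serre}. In particular, $\gamma$ is an integer. If $\sigma\in\Sigma\setminus E$, the same count gives
$$v(\Pi_\sigma)=\gamma-(b+1)+i(\sigma)<\gamma.$$
The operator
$$\lambda:=\sum_{\sigma\in\Sigma}\frac{s^\gamma}{\Pi_\sigma}\,\sigma$$
therefore has integral coefficients, and its reduction $\bar\lambda$ is supported on $E$.

Every element of $\Og_{K'}$ has the form $Q(s)$ with $Q\in\Og_K[X]$. The sum $\sum_{\sigma\in\Sigma} Q(\sigma s)/\Pi_\sigma$ is the divided difference of $Q$ at the nodes $\sigma s$, so it is integral. Hence $\lambda(\Og_{K'})\subseteq s^\gamma\Og_{K'}$. Put $\lambda_w:=s^w\circ\lambda\circ s^{-w}$. Its coefficients are those of $\lambda$ multiplied by the units $(s/\sigma s)^w$, and these are congruent to $1$ for $\sigma\in E$. This proves (i).

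For $\sigma\in E$ and $\tau\notin E$, the quotient $(\sigma s-\tau s)/(s-\tau s)$ is congruent to $1$ modulo $s$. So, up to a common factor in $k^\times$, the coefficient $\bar a_\sigma$ of $\sigma\in\Sigma\cap E$ in $\bar\lambda$ equals
$$\prod_{\tau\in\Sigma\cap E,\ \tau\ne\sigma}(\theta(\sigma)-\theta(\tau))^{-1}.$$
These are the coefficients of a divided difference of order $q/p$ over $k$. Consequently, for $Q\in k[X]$, the sum $\sum\bar a_\sigma Q(\theta(\sigma))$ vanishes if $\deg Q<q/p$ and is non-zero if $\deg Q=q/p$.

Now $\chi$, viewed as a $k$-valued function, is a non-zero multiple of $Q_\chi\circ\theta$, where
$$Q_\chi(X):=\prod_{\tau\in\ker\chi}(X-\theta(\tau))$$
is an additive polynomial of degree $q/p$. Thus $\sum\bar a_\sigma=0$ and $\sum\bar a_\sigma\chi(\sigma)\ne0$. This says that the image of $\bar\lambda$ lies in the augmentation ideal of $k[\Z/p\Z]$ but not in its square, which proves (ii).
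\end{proof}

\subsection{Wild slopes}

For the rest of this section, $A$ is an Abelian variety over $K$ with potentially good reduction, and $u$ is a slope of $A$. Let $L/K$ be the finite Galois extension cut out by $V(A)$, and let $K'\subseteq L$ be the fixed field of $\Gal(L/K)^{u+}$. Put $G:=\Gal(K'/K)$ and $e:=[K':K]$. The largest upper break of $G$ is $u$.

The group $G$ acts semilinearly on $\mathscr{H}:=\mathscr{A}_{K'}^0$, and therefore by $k$-automorphisms on $\mathscr{H}_k$. The latter group is an extension of an Abelian variety by a unipotent group. There is a $G$-equivariant identification
\begin{equation}\label{tate}
V_\ell(\mathscr{H}_k)=V(A)^{I^{u+}}
\end{equation}
by \cite[Exposé IX, 2.2]{SGA7}.

\begin{proposition}\label{wildslope}
If $u>0$, then $12\,c(A,K'/K)\ge(u+1)\,m_u(A)$.
\end{proposition}

\begin{proof}
Put $\mathscr{G}:=\mathscr{A}^0\times_{\Og_K}\Og_{K'}$. We apply Section 3 to the base change morphism $f\colon\mathscr{G}\to\mathscr{H}$, and we use the notation $E,\gamma,\bar\lambda,\lambda_w$ of Lemma \ref{divided}.

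The map $f$ is $G$-equivariant, and $G$ acts on $\Og_{\mathscr{G},0}=\Og_{\mathscr{A},0}\otimes_{\Og_K}\Og_{K'}$ through the second factor only. Hence $\lambda_w$ maps $s^w\Og_{\mathscr{G},0}$ into $s^{w+\gamma}\Og_{\mathscr{G},0}$. Since $\mathscr{G}_k$ is integral, divisibility by powers of $s$ can be tested in this local ring. The stalks of the $\mathscr{I}_w$ at the origin are therefore $G$-stable, and they satisfy $\lambda_w\mathscr{I}_w\subseteq\mathscr{I}_{w+\gamma}$. Reducing modulo $s$, we find that
\begin{equation}\label{raise}
\bar\lambda F^w\subseteq F^{w+\gamma}\qquad(w\ge0)
\end{equation}
in $\Og_{\mathscr{H}_k,0}$.

For large $n$, multiplication by $p^n$ kills the unipotent part of $\mathscr{H}_k$. Its image is then a $G$-stable Abelian subvariety with the same $\ell$-adic Tate module as $\mathscr{H}_k$. Put
$$B:=\sum_{\sigma\in E}(\sigma-1)\,p^n\mathscr{H}_k .$$
By \eqref{tate}, this is an Abelian variety of dimension $m_u(A)/2$, and $B^E$ is finite.

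Give the coordinate ring $R$ of the formal group $\widehat B$ the image filtration. The image of $\mathscr{G}_k$ is fixed pointwise by $G$, so it meets $B$ in a finite scheme. Thus $R/F^1$ has finite length. By Proposition \ref{formula}, we have $\delta(R)\le e\,c(A,K'/K)$. Lemmas \ref{hopf} and \ref{criterion} now show that $\widehat B$ carries a weight filtration, and Proposition \ref{structure}(iv) gives
\begin{equation}\label{upper}
\nu(\widehat B)\le e\,c(A,K'/K).
\end{equation}

Using the idempotents of $\Q[E]$, choose $E$-stable Abelian subvarieties $0=B_0\subset\dots\subset B_l=B$ with the following property: $E$ acts on $C_j:=B_j/B_{j-1}$ through a quotient of order $p$, and a generator $\sigma_j$ of this quotient satisfies $1+\sigma_j+\dots+\sigma_j^{p-1}=0$. The characteristic polynomial of $\sigma_j$ is then the $N_j$-th power of the $p$-th cyclotomic polynomial, where $N_j=2\dim C_j/(p-1)$. In particular, $N_j$ is an integer and $\deg(\sigma_j-1)=p^{N_j}$.

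By Lemma \ref{additive}, each $\widehat C_j$ inherits an $E$-stable weight filtration, and this filtration again satisfies \eqref{raise}. By Lemma \ref{divided}(ii), the operator $\sigma_j^*-1$ on the coordinate ring of $\widehat C_j$ is the product of $\bar\lambda$ and an element of $k[E]$. So it maps $F^w$ into $F^{w+\gamma}$, and Proposition \ref{key} applies. We conclude that
$$\nu(\widehat B)=\sum_j\nu(\widehat C_j)\ge\frac{p\gamma}{6}\sum_j\dim C_j=\frac{e(u+1)\,m_u(A)}{12}.$$
Together with \eqref{upper}, this proves the proposition.
\end{proof}

\subsection{The tame slope}

In the tame case we can use Edixhoven's description \cite{Ed} of the index of Lie algebras by characters.

\begin{proposition}\label{tameslope}
If $u=0$, then $12\,c(A,K'/K)\ge m_0(A)$.
\end{proposition}

\begin{proof}
The group $G$ is cyclic of order $e$ invertible in $k$. Choose a uniformiser $s$ of $K'$ on which $G$ acts by a character $\theta$. The module $\Lie\mathscr{H}$ has a basis of eigenvectors $b_i$, with characters $\theta^{-j_i}$ where $0\le j_i<e$. Its $G$-invariants are spanned by the $s^{j_i}b_i$, and they contain $\Lie\mathscr{A}$. Hence
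$$c(A,K'/K)\ge\sum_i j_i/e.$$

Let $B$ be the maximal Abelian quotient of $\mathscr{H}_k$. Up to an equivariant isogeny of degree invertible in $k$, it is a product of Abelian varieties $B_n$, for $n\mid e$, where a generator of $G$ has characteristic polynomial $\Phi_n^{l_n}$ on $B_n$. Here $\Phi_n$ is the cyclotomic polynomial. By \eqref{tate}, we have $m_0(A)=2\sum_{n>1}\dim B_n$. Since $\Lie B$ is a quotient of $\Lie\mathscr{H}_k$, it suffices to show that, for $n>1$, the numbers $j/e$ attached to the characters of $\Lie B_n$ have mean at least $1/6$.

These numbers have the form $a/n$ with $0<a<n$ and $\gcd(a,n)=1$. Each of them occurs at most $l_n$ times, because the dual of $\Lie B_n$ is a subspace of $H^1_{\mathrm{dR}}(B_n)$. So they make up one half of the list in which every such $a/n$ is repeated $l_n$ times. That list is symmetric about $1/2$. The mean in question is therefore at least the mean $\eta$ of the numbers $\min\{a/n,1-a/n\}$. Now
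$$\prod_a2\sin(\pi a/n)=\Phi_n(1)\ge1,$$
and $x\mapsto\log(2\sin\pi x)$ is concave on $(0,1/2]$. Jensen's inequality gives $2\sin\pi\eta\ge1$, that is, $\eta\ge1/6$.
\end{proof}

\section{Proofs of the main theorems}

We shall use the identity
\begin{equation}\label{tower}
c(A)=c(A,K'/K)+\frac{c(A_{K'})}{[K':K]},
\end{equation}
which follows from the definition for every finite separable extension $K'/K$.

\begin{proof}[Proof of Theorem \ref{main}]
Write $\Sigma(A):=\sum_j(u_j-u_{j-1})\,m_{u_j}(A)$. This quantity is additive in $V(A)$ and is at most $a(A)$.

Suppose first that $A$ is an Abelian variety with potentially good reduction. Omitting those $u_j$ which are not slopes can only increase $\Sigma(A)$, so we may assume that all of them are slopes. We argue by induction on $n$, the case $n=0$ being trivial. Let $K'/K$ be the extension attached to $u_1$ in Section 4, and let $e$ be its degree and $\psi$ its Herbrand function. Propositions \ref{wildslope} and \ref{tameslope} give
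$$12\,c(A,K'/K)\ge(u_1+1)\,m_{u_1}(A).$$
For $u>u_1$ we have $\psi(u)=\psi(u_1)+e(u-u_1)$ and $m_{\psi(u)}(A_{K'})=m_u(A)$. Applying the induction hypothesis to $A_{K'}$ and $\psi(u_2),\dots,\psi(u_n)$, we obtain
$$12\,c(A_{K'})\ge e\sum_{j\ge2}(u_j-u_{j-1})\,m_{u_j}(A).$$
The claim now follows from \eqref{tower}.

For a torus $T$ we have $\Sigma(T)\le a(T)=2\,c(T)$ by \cite{CY}. For the general case we use the additivity theorem \cite[Theorem 2.11]{OS}: if $0\to T\to A_1\to A_2\to0$ is an exact sequence of semiabelian varieties and $T$ is a torus, then $c(A_1)=c(T)+c(A_2)$. It reduces us to the case where $A$ is an Abelian variety.

Let $0\to T\to\widetilde A\to B\to0$ be the Raynaud extension which uniformises $A$, so that $B$ has potentially good reduction. Then $c(A)=c(\widetilde A)=c(T)+c(B)$, by \cite[Theorem 2.3]{BX} and additivity. The period lattice is isogenous to the character lattice of $T$, so $V(A)\cong V(T)^{\oplus2}\oplus V(B)$. Therefore
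$$\Sigma(A)=2\,\Sigma(T)+\Sigma(B)\le4\,c(T)+12\,c(B)\le12\,c(A).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{wildthm}]
Let $K(d)/K$ be the tame extension of degree $d$. By \eqref{tower},
$$c_{\wild}(A)=\inf_d\,c(A_{K(d)})/d.$$
For $u>0$ we have $m_{du}(A_{K(d)})=m_u(A)$, so Theorem \ref{main} gives $12\,c(A_{K(d)})/d\ge(u+1/d)\,m_u(A)$. This proves the inequality. If $c_{\wild}(A)=0$, it follows that $A$ has no positive slope and is therefore tamely ramified. The converse is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compthm}]
Each $m_u(A)$ is even. This was seen in Section 4 in the case of potentially good reduction, and it follows in general from $V(A)\cong V(T)^{\oplus2}\oplus V(B)$. Hence $r\le g$. Summing the first inequality of Theorem \ref{main} over all slopes proves (i), as well as the first case of (ii).

For the second case of (ii), let $A_L\cong B\times_kL$, where $L/K$ is Galois with group $G$ and $B$ is an Abelian variety over $k$. The descent datum defines an action of $G$ on $B$. The reduced identity components of the fixed loci of the groups $G^u$ form a $G$-stable filtration of $B$. It descends to a filtration of $A$ by Abelian subvarieties, each of whose graded pieces has at most one slope.

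Let $0\to A_1\to A_2\to A_3\to0$ be one of the resulting exact sequences. Its Néron models over $\Og_L$ are constant, so they form an exact sequence. In this situation, \cite[Proposition 2.9 and the proof of Theorem 2.12]{OS} identify $c(A_2)-c(A_1)-c(A_3)$ with the dimension of an algebraic group over $k$. So this difference is non-negative. Since $a(-)$ is additive, the assertion follows from the first case.

For (iii), let $L/K$ be the extension cut out by $V(A)$, which is the minimal one giving semiabelian reduction. Its largest upper break is the largest slope $u$ of $A$. If $b$ is the corresponding lower break, then $d(A)=u+1-(b+1)/[L:K]$. Since $m_u(A)\ge2$, we obtain
$$d(A)<u+1\le\min\{6\,c(A),\ a(A)/2\}.$$

It remains to show that $c(A)\le g\,d(A)$. By the Néron mapping property, the trace map extends to a morphism $\Res_{\Og_L/\Og_K}\mathscr{A}_L\to\mathscr{A}$. Hence $\Tr(\Lie\mathscr{A}_L)\subseteq\Lie\mathscr{A}$. Let $(\alpha_i)$ be a basis of $\Og_L$ over $\Og_K$, and let $(\beta_i)$ be the dual basis of the inverse different $\mathfrak{D}^{-1}$. Then $x=\sum_i\alpha_i\Tr(\beta_ix)$ for all $x\in\Lie A_L$. It follows that $\mathfrak{D}$ annihilates $\Lie\mathscr{A}_L/(\Lie\mathscr{A}\otimes\Og_L)$, and this module has at most $g$ generators.
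\end{proof}

\section{Examples and applications}

\subsection{Optimality}\label{sharp}

Let $K=k(\!(t)\!)$ with $p=2$, let $j\ge1$, and put $u:=6j-1$. Consider the elliptic curve
$$A\colon\ y^2+y=x^3+t^{-u}.$$
It is the twist of a constant supersingular curve by a quadratic character with break $u$. So its only slope is $u$, and $m_u(A)=2$. Rescaling the coordinates gives the equation $y^2+t^{3j}y=x^3+t$. This defines a regular model, so it is minimal, and its discriminant has valuation $12j$. Thus
$$12\,c(A)=12j=(u+1)\,m_u(A).$$
The same rescaling over $K(d)$ shows that $c(A_{K(d)})\le\lceil du/6\rceil$. Hence $c_{\wild}(A)\le u/6$, and equality holds in Theorem \ref{wildthm} as well. Powers of $A$ give equality in every dimension. For $p\notin\{2,3\}$, the tame slope attains the bound for elliptic curves of Kodaira type II.

The twist of a constant ordinary elliptic curve by the same character has the same representation $V(A)$, but Tate's algorithm shows that its base change conductor is $3j$. So the inequalities above cannot be replaced by a formula in terms of $V(A)$.

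\subsection{Heights}

Let $F$ be a number field or the function field of a smooth proper curve over a perfect field. For a finite place $v$, let $\deg v$ be the logarithm of the order of the residue field in the first case, and the degree of $v$ in the second.

For an Abelian variety $A$ over $F$, let $h(A)$ be the (Arakelov) degree of the Hodge line bundle of its Néron model. Put $h_{\mathrm{st}}(A):=h(A_{F'})/[F':F]$, where $F'/F$ is a finite separable extension over which $A$ has semiabelian reduction everywhere. Denoting the local invariants at $v$ by a subscript, we have
$$h(A)-h_{\mathrm{st}}(A)=\sum_vc_v(A)\deg v.$$
Theorem \ref{compthm} therefore implies the following.

\begin{corollary}\label{heights}
For every Abelian variety $A$ of dimension $g$ over $F$,
\begin{align*}
\sum_va_v(A)\deg v&\le12\,g\,\bigl(h(A)-h_{\mathrm{st}}(A)\bigr),\\
\sum_vd_v(A)\deg v&\le6\,\bigl(h(A)-h_{\mathrm{st}}(A)\bigr).
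\end{align*}
The factor $12g$ can be replaced by $12$ if $A$ has at most one slope at each place.
\end{corollary}

The last condition holds for the Abelian varieties attached to newforms with trivial character.

\begin{corollary}\label{newforms}
Let $A$ be an Abelian variety of dimension $g$ over $\Q$ which is isogenous to the quotient of $J_0(N)$ attached to a newform of level $N$. Then
$$h(A)-h_{\mathrm{st}}(A)\ge\frac g{12}\sum_{p^2\mid N}v_p(N)\log p .$$
\end{corollary}

\begin{proof}
Let $p^2\mid N$. After extending scalars, the Tate module of $A$ is a sum of $g$ two-dimensional representations. Each of them has conductor exponent $v_p(N)$ \cite{Car}, and its determinant is trivial on inertia. The condition on the determinant implies that a subgroup of inertia fixes either all or none of the non-zero vectors in the semisimplification. Inertia itself fixes none, because a unipotent action would give conductor exponent at most $1$.

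Each summand therefore has a single slope $u$, and $2(u+1)=v_p(N)$. Hence $A$ has only one slope at $p$, and $a_p(A)=g\,v_p(N)$. The claim follows from Theorem \ref{compthm}(ii).
\end{proof}

\end{document}
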